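# Sharp enhanced dissipation near monotone shear flows: the regularity of the profile sets the rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D Navier–Stokes equations on $\mathbb T\times\mathbb R$, linearized at a spectrally stable monotone shear flow of Gevrey class $1/s$. We show that the $k$-th mode decays like
$$\exp\big(-c\min\{\nu k^2t^3,\ \nu^{\frac{1-s}{3-s}}|k|^{\frac2{3-s}}t\}\big)$$
in Sobolev and Gevrey norms of the vorticity profile, with no loss of regularity and with constants independent of $\nu$. Under the hypotheses of Jia's theorem, this raises the long-time rate from $\nu^{1/3}|k|^{2/3}$ to $\nu^{1/5}|k|^{4/5}$. We prove that the new rates are optimal by showing that Orr–Sommerfeld eigenvalues occur at that depth.

## 1. Introduction

The $k$-th Fourier mode, $k\in\mathbb Z\setminus\{0\}$, of the vorticity equation linearized at $(b(y),0)$ solves
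$$\partial_t\omega+ikb\,\omega-ikb''\psi=\nu(\partial_y^2-k^2)\omega,\qquad(\partial_y^2-k^2)\psi=\omega,\qquad y\in\mathbb R.\tag{1}$$
With $v=b(y)$, define the profiles $F,\Phi$ by
$$\omega=e^{-ikvt}F(t,v),\qquad \psi=e^{-ikvt}\Phi(t,v).$$
We write $\|\cdot\|$ for the $L^2$ norm and its operator norm, and $\langle k,\xi\rangle=(1+k^2+\xi^2)^{1/2}$.

### Previous results

Jia [9, Theorem 1.3] assumes that $\inf b'>0$, that $b''$ is compactly supported and Gevrey-2, and that the Rayleigh operators $b-b''(\partial_y^2-k^2)^{-1}$ have no eigenvalues. He proves
$$\|F(t)\|\lesssim e^{-\nu k^2t-c\nu^{1/3}|k|^{2/3}t}\|F(0)\|.$$
He also proves Gevrey-2 bounds on $F$ and $\Phi$, whose only decay factor is $e^{-\nu k^2t}$.

Beekie and He [1] obtain the rate $\nu^{1/3}|k|^{2/3}$ in Sobolev norms of the profile for $t\le c/\nu$, as part of a nonlinear threshold theorem. Li and Zhao [10] prove nonlinear stability, with rate $\nu^{1/3}$, near shear flows that remain spectrally stable under the heat flow. No-slip channels are treated in [3, 11]. To my knowledge, $\nu^{1/3}|k|^{2/3}$ is the best enhanced dissipation rate previously proved for (1) with general monotone $b$. For Couette flow, Kelvin's explicit solution gives the factor $e^{-\nu k^2t^3/12}$.

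There are related local spectral results for semiclassical operators. In terms of $\epsilon=h^2=\nu/|k|$, they give spectrum-free regions of size:

- $(\epsilon\log^2\epsilon)^{1/3}$ for smooth subelliptic symbols (Sjöstrand [14], following Bordeaux Montrieux);
- $\epsilon^{(1-s)/2}$ for nontrapping Gevrey-$1/s$ symbols (Xiong [15]);
- order one for analytic symbols (Dencker, Sjöstrand and Zworski [5]).

These results do not cover the nonlocal term in (1). For analytic flows in a channel, Jézéquel and Wang [8] show that Orr–Sommerfeld eigenvalues converge locally to Rayleigh resonances.

### New results

Fix $s\in[0,1]$. Our hypotheses are the following.

**(M)** $b'\ge\sigma>0$.

**(R$_s$)** $b'\in\mathcal G_s$. For $s>0$, $f\in\mathcal G_s$ means that $\|f^{(n)}\|_\infty\le C_0^{n+1}(n!)^{1/s}$ for some $C_0$ and all $n\ge0$. For $s=0$ we set $\mathcal G_0=C_b^m$, for a fixed integer $m\ge4$.

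**(S)** For each $k\neq0$, the Rayleigh operator has no $L^2$ eigenvalue in $\mathbb C$. The same holds for each locally uniform limit of $b(\cdot+y_n)-b(y_n)$ with $|y_n|\to\infty$.

If $b''\to0$ at infinity, these limits are Couette flows, so the second part of (S) is automatic. Thus Jia's hypotheses imply (M), (R$_{1/2}$) and (S). Define
$$\Gamma_s=\begin{cases}\nu^{\frac{1-s}{3-s}}|k|^{\frac2{3-s}},&0<s\le1,\\ \nu^{1/3}|k|^{2/3}\log^{2/3}(|k|/\nu),&s=0,\end{cases}\qquad E_s(t)=\min\{\nu k^2t^3,\ \Gamma_st\}.$$

**Theorem 1 (decay).** *Assume* (M), (R$_s$), (S). *There are $\nu_0,c,\lambda_0>0$ with the following property. Let $|\lambda|\le\lambda_0$ and $N\in\mathbb R$, with $|N|\le m-4$ if $s=0$. Put $W(\xi)=\langle k,\xi\rangle^Ne^{\lambda\langle k,\xi\rangle^s}$. Then for $0<\nu\le\nu_0$, $k\ne0$, $t\ge0$ and $F(0)\in L^2$,*
$$\|W\widehat F(t)\|+\|\langle k,\xi-kt\rangle^2W\widehat\Phi(t)\|\le Ce^{-\nu k^2t-cE_s(t)}\|W\widehat F(0)\|,\tag{2}$$
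*where $C$ depends only on $b,s,N$.*

Since $E_s(t)\ge\nu^{1/3}|k|^{2/3}t-1$, estimate (2) contains all three estimates of Jia's theorem. Decay still begins at time $\nu^{-1/3}|k|^{-2/3}$. After that it is cubic-exponential, until it settles at the rate $\Gamma_s$:

| Regularity of $b'$ | Rate $\Gamma_s$ |
|---|---|
| $C_b^4$ | $\nu^{1/3}\lvert k\rvert^{2/3}\log^{2/3}(\lvert k\rvert/\nu)$ |
| Gevrey-2, as in [9] | $\nu^{1/5}\lvert k\rvert^{4/5}$ |
| analytic | $\lvert k\rvert$, independent of $\nu$ |

Taking $N=2$ in (2) gives the inviscid damping rate $\langle t\rangle^{-2}$ for $\psi$, multiplied by the same exponential factor.

Couette flow has no eigenvalues, so these rates cannot be attained by every flow. We prove optimality for almost every member of one-parameter families.

Let $\beta\in C^4(\mathbb R;\mathbb R)$ have $\langle v\rangle^3\beta^{(j)}$ bounded for $0\le j\le4$. Define $b_\theta$ by
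$$b_\theta'=1+\theta\beta(b_\theta),\qquad b_\theta(0)=0.$$
Let $J\ni0$ be a nondegenerate compact interval on which $b_\theta$ satisfies (M) and (S). Every sufficiently short interval qualifies (Section 6.1). Write the solution operator of (1) as $e^{-\nu k^2t}e^{t\mathcal L_\theta}$, and put
$$\operatorname{gap}(\theta)=\inf\{-\operatorname{Re}z:\ z\text{ is an eigenvalue of }\mathcal L_\theta\},\qquad\inf\emptyset=+\infty.$$
Finally, let $\Omega(r)=r^s$ if $s>0$, and $\Omega(r)=\log(1+r)$ if $s=0$.

**Theorem 2 (optimality and converse).**

**(a)** *Suppose that $\beta\in\mathcal G_s$ and that $|\widehat\beta(\xi)|\ge e^{-C_1\Omega(\xi)}$ for some $C_1$ and all large $\xi$. Then for all small $\nu$, all $k\ne0$ and all $t\ge0$,*
$$\inf_J\operatorname{gap}\ge c\,\Gamma_s,\qquad\int_J\operatorname{gap}(\theta)\,d\theta\le C\,\Gamma_s,\qquad\int_J\log\|e^{t\mathcal L_\theta}\|\,d\theta\ge-C(1+E_s(t)).$$
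*In particular, for almost every $\theta\in J$ and every $k\neq0$,*
$$0<\liminf_{\nu\to0}\operatorname{gap}(\theta)/\Gamma_s<\infty.$$
*Such $\beta$ exist for every $s\in[0,1]$, with compact support if $s<1$.*

**(b)** *Let $\beta$ be any function as in the preceding paragraph, and fix $s\in(0,1]$ and $k\ne0$. For almost every $\theta\in J$,*
$$\liminf_{\nu\to0}\operatorname{gap}(\theta)/\Gamma_s>0\quad\Longleftrightarrow\quad b_\theta'\in\mathcal G_s .$$

Thus $1/5$ is the optimal exponent under Jia's hypotheses, even for a fixed flow arbitrarily close to Couette flow.

**Theorem 3 (unforced flows).** *Assume* (M) *and* (R$_s$), *and suppose that $b(\alpha,\cdot)=e^{\alpha\partial_y^2}b$ satisfies* (S) *for every $\alpha\ge0$. Then Theorem 1 holds for* (1) *with $b(y)$ replaced by $b(\nu t,y)$ and with $v=b(\nu t,y)$.*

All three theorems concern the linearized equation.

### Method

We first prove an $L^2$ bound that survives small operator-valued perturbations of the coefficients. Conjugating by Fourier weights then gives Theorem 1. Making $\theta$ complex and computing a trace gives Theorem 2.

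Several ingredients come from earlier work:

- The exclusion of real resonances in Lemma 5 follows the argument in [9].
- Monotone Fourier multipliers for shear flows appear in [2, 16]; see also the conjugate operator method of [7].
- The exponential weight is an escape function in the spirit of [5, 14].
- Using subharmonicity to produce spectrum generically is an idea of Christiansen [4].

## 2. Preliminaries

By complex conjugation we may take $k\ge1$. We use $\widehat f(\xi)=\int fe^{-iv\xi}dv$, $\partial=\partial_v$ and $D=-i\partial$. Set
$$\epsilon=\nu/k,\qquad\tau=kt,\qquad B(v)=b'(y),\qquad f(\tau,v)=e^{\nu k^2t}\omega(t,y).$$
Unless indicated, constants are independent of $\epsilon$, $k$ and the length $T$ of the time interval.

Under (M), $b'\in\mathcal G_s$ if and only if $B\in\mathcal G_s$, with controlled constants. For $s=0$ this is the chain rule. For $s>0$ it is standard, and we recall the argument. Gevrey classes are closed under reciprocals of functions bounded away from zero. Moreover, $(p\partial)^nh$ is a sum of monomials $h^{(a_0)}p^{(a_1)}\cdots p^{(a_n)}$ with $\sum a_i=n$. We have $\prod a_i!^{1/s}\le n!^{1/s-1}\prod a_i!$. Testing with $p=h=(1-v)^{-1}$ at $v=0$ shows that the products $\prod a_i!$ sum to $(2n-1)!!\le2^nn!$. Apply this to $\partial_v=(1/b')\partial_y$ and $\partial_y=B\partial_v$.

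For an operator $M$, write
$$M'=[\partial,M],\qquad\Delta_M=(M\partial)^2-k^2,\qquad K_M=iMM'\Delta_M^{-1}.$$
With $\mathcal D=\partial_\tau+iv$, equation (1) becomes
$$\mathcal Df=\epsilon(B\partial)^2f+K_Bf.\tag{3}$$
On the Fourier side, $\mathcal D$ is $\partial_\tau-\partial_\xi$.

Write $L^2H^a=L^2(0,T;H^a)$. Solutions are taken in
$$\mathcal E=\{u\in L^2H^1:\ \mathcal Du\in L^2H^{-1}\}.$$
Lions' variational theory [6, Ch. XVIII], applied to $e^{iv\tau}u$, gives two facts. First, $\mathcal E\subset C([0,T];L^2)$ and $\frac d{d\tau}\|u\|^2=2\operatorname{Re}\langle\mathcal Du,u\rangle$. Second, suppose that $P(\tau):H^1\to H^{-1}$ is bounded and measurable, and that $-P$ satisfies a Gårding inequality. Then $u\mapsto(\mathcal Du-Pu,u(0))$ is an isomorphism from $\mathcal E$ onto $L^2H^{-1}\times L^2$.

Let $\Pi_n=\mathbf 1_{[n,n+1)}(D)$. For a bounded operator $M$ on $L^2$, define
$$[M]_j=\sup_{n\in\mathbb Z}\|\Pi_{n+j}M\Pi_n\|,\qquad\|M\|_*=\sum_{j\in\mathbb Z}\langle j\rangle^2[M]_j.$$
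Orthogonality gives $\|M\|\le\sum_j[M]_j$. For a bounded real function $g$, put $M^g=e^{g(D)}Me^{-g(D)}$.

**Lemma 4.**

(i) $(|j|-1)[M]_j\le[M']_j\le(|j|+1)[M]_j$.

(ii) *If $|g(\xi)-g(\eta)|\le\rho(|\xi-\eta|)$ with $\rho$ nondecreasing, then*
$$[M^g-M]_j\le\big(e^{\rho(|j|+1)+\rho(1)}-1\big)[M]_j.$$

*Proof.* Let $X=\Pi_{n+j}M\Pi_n$. Part (i) follows from
$$[D,X]=jX+(D-n-j-\tfrac12)X-X(D-n-\tfrac12).$$
For (ii), write $X^g=e^{g(D)-g(n)}Xe^{g(n)-g(D)}$. On the range of $\Pi_{n+j}$, the left factor differs from the identity by at most $e^{\rho(|j|+1)}-1$. On the range of $\Pi_n$, the right factor differs from the identity by at most $e^{\rho(1)}-1$. ∎

By (i), $\|M\|+\|M'\|+\|M''\|\lesssim\|M\|_*$. Hence $M$ and $M'$ are bounded on $H^1$, and by duality on $H^{-1}$, with norms $\lesssim\|M\|_*$.

Part (i) also gives $[B]_j\le(|j|-1)^{-n}\|B^{(n)}\|_\infty$ for $|j|\ge2$. Optimizing in $n$,
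$$[B]_j\lesssim e^{-c|j|^s}\quad(s>0),\qquad[B]_j\lesssim\langle j\rangle^{-m}\quad(s=0).\tag{4}$$

In the variable $y$ we have $\Delta_B=\partial_y^2-k^2$, and the change of variables preserves $H^j$ for $-1\le j\le2$. Therefore
$$\|\Delta_B^{-1}\|_{H^{-1}\to H^1}+k\|\Delta_B^{-1}\|_{H^{-1}\to L^2}+\|\langle k,D\rangle^2\Delta_B^{-1}\|\le C.\tag{5}$$
If $\|M-B\|_*$ is small, then $\Delta_M-\Delta_B$ has norm $O(\|M-B\|_*)$ both from $H^1$ to $H^{-1}$ and from $H^2$ to $L^2$. A Neumann series gives
$$\|\langle k,D\rangle^2\Delta_M^{-1}\|\le C,\qquad\|K_M-K_B\|_{H^{-1}\to H^1}\le C\|M-B\|_*.\tag{6}$$

## 3. The inviscid estimate

Let $U_0h(\tau)=\int_0^\tau e^{-ivr}h(\tau-r)\,dr$. This is the solution of $\mathcal Dw=h$ with $w(0)=0$. By the Minkowski and Cauchy–Schwarz inequalities,
$$\|\widehat{U_0h}(\cdot,\xi)\|_{L^2_\tau}\le\int_\xi^\infty\|\widehat h(\cdot,\eta)\|_{L^2_\tau}\,d\eta\lesssim(1+\xi_+)^{-1/2}\|h\|_{L^2H^1}.\tag{7}$$
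In particular, $U_0:L^2H^1\to L^2H^{-1}$ is bounded.

For $\operatorname{Re}z\ge0$ define
$$\widehat{\mathcal R(z)h}(\xi)=\int_\xi^\infty e^{-z(\eta-\xi)}\widehat h(\eta)\,d\eta.$$
When $\operatorname{Re}z>0$, this is multiplication by $(z+iv)^{-1}$. Since $\langle\xi\rangle^{-1}\langle\eta\rangle^{-3/4}\in L^2(\mathbb R^2)$, the operators $\mathcal R(z):H^{3/4}\to H^{-1}$ are Hilbert–Schmidt and uniformly bounded. By dominated convergence they are norm continuous in $z$, holomorphic for $\operatorname{Re}z>0$, and tend to zero as $\operatorname{Re}z\to\infty$.

**Lemma 5.** *Assume* (M), (R$_0$), (S). *The operator $1-\mathcal R(z)K_B$ is invertible on $H^{-1}$, with inverse bounded uniformly in $k\ge1$ and $\operatorname{Re}z\ge0$. Consequently, for all $u\in L^2H^{-1}$,*
$$\|u\|_{L^2H^{-1}}\le C\|u-U_0K_Bu\|_{L^2H^{-1}}.\tag{8}$$

*Proof.* By (5) and interpolation, $\|K_B\|_{H^{-1}\to H^{3/4}}\lesssim k^{-1/4}$. This settles large $k$, so fix $k$.

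Let $\mathcal H$ be the closure of the set of translates of $B$ in $C^2_{\rm loc}$. It is compact by the Arzelà–Ascoli theorem. By (S), the Rayleigh operator $v-AA'\Delta_A^{-1}$ has no eigenvalue for any $A\in\mathcal H$. Translating in $v$ removes $\operatorname{Im}z$. It therefore suffices to consider $1-\mathcal R(z)K_A$ for $(A,z)$ in the compact set $\mathcal H\times[0,\infty]$, where $\mathcal R(\infty)=0$.

This family is norm continuous. Indeed, suppose $A_n\to A$ in $\mathcal H$. Multiplication by $A_n$ and by $A_n'$ converges strongly on $H^{\pm1}$. By (5) and the resolvent identity, $K_{A_n}^*\to K_A^*$ strongly. Since $\mathcal R(z)$ is compact, $\mathcal R(z)K_{A_n}\to\mathcal R(z)K_A$ in norm. By compactness and the Fredholm alternative, it remains to prove injectivity.

Suppose $u=\mathcal R(z)K_Au$, and put $\phi=\Delta_A^{-1}u\in H^1$. If $0<z<\infty$, then $u=AA'\phi/(v-iz)\in L^2$, and (S) gives $u=0$.

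If $z=0$, then $u=\lim_{r\downarrow0}AA'\phi/(v-ir)$ in $H^{-1}$. Pairing with $\phi/A$ gives
$$-\int\Big(A|\phi'|^2+\frac{k^2}A|\phi|^2\Big)dv=\lim_{r\downarrow0}\int\frac{A'|\phi|^2}{v-ir}\,dv.$$
The imaginary part yields $A'(0)|\phi(0)|^2=0$. Thus $AA'\phi\in H^1$ vanishes at $0$, and Hardy's inequality gives $u=AA'\phi/v\in L^2$. Again (S) gives $u=0$.

To prove (8), extend $h=u-U_0K_Bu$ by zero for $\tau>T$. Continue $u$ to $(0,\infty)$ as the solution of the Volterra equation $u=h+U_0K_Bu$. The kernel is uniformly bounded on $H^{-1}$, so $u$ grows at most exponentially. For large $\operatorname{Re}z$, the Laplace transforms satisfy
$$\widetilde u(z)=(1-\mathcal R(z)K_B)^{-1}\widetilde h(z).$$
The multiplier is bounded and holomorphic on $\operatorname{Re}z>0$. The Paley–Wiener theorem gives (8). ∎

## 4. A viscous estimate that is stable under perturbations

**Proposition 6.** *Assume* (M), (R$_0$), (S). *There are $\delta,C>0$ with the following property. Let $0<\epsilon\le\delta$ and $k\ge1$. Let $M(\tau)$ be strongly measurable and $d(\tau,\xi)$ measurable, with*
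$$\|M(\tau)-B\|_*\le\delta,\qquad0\le d(\tau,\xi)\le\min\{\delta,\ \sigma^2\epsilon\xi^2/4\}.$$
*Then every solution $u\in\mathcal E$ of*
$$\mathcal Du=\epsilon(M\partial)^2u+d(\tau,D)u+K_Mu\tag{9}$$
*satisfies $\|u(\tau)\|\le C\|u(0)\|$.*

*Proof.* Put $P=\epsilon(M\partial)^2+d(\tau,D)$.

**Step 1: the equation $\mathcal Dw=Pw+h$.** For $0<\kappa\le1$ and $A\ge1$, let
$$q_\kappa(\xi)=\kappa+\int_{-\infty}^{\xi/A}(1+|r|)^{-3/2}dr,\qquad g_0=\tfrac12\log q_\kappa .$$
Peetre's inequality gives $|g_0(\xi)-g_0(\eta)|\le\frac34\log(1+|\xi-\eta|/A)$. By Lemma 4, the operator $\widetilde M=M^{g_0}$ satisfies
$$\|\widetilde M-M\|+\|\widetilde M'-M'\|\le C/A,$$
uniformly in $\kappa$. Fix $A$ large and take $\delta$ small, so that $\|\widetilde M^2-B^2\|\le\sigma^2/2$.

We have $(\widetilde M\partial)^2=\partial\widetilde M^2\partial-\widetilde M'\widetilde M\partial$. Using the bound on $d$, for $\zeta\in H^1$,
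$$\operatorname{Re}\langle P^{g_0}\zeta,\zeta\rangle\le\epsilon\Big(-\frac{\sigma^2}4\|\zeta'\|^2+C\|\zeta'\|\|\zeta\|\Big)\le\epsilon\Big(C\|\zeta\|^2-\frac{\sigma^2}8\|\zeta'\|^2\Big).$$
The right side is at most $C'\epsilon\|\zeta\|_{H^{-3/4}}^2$, because $C-\sigma^2\xi^2/8$ is positive only on a bounded set. The same computation without $g_0$ is the Gårding inequality needed to solve the equation.

Take $\zeta=q_\kappa(D)^{1/2}w$. Since $q_\kappa\le5$,
$$\frac d{d\tau}\|\zeta\|^2+\langle q_\kappa'(D)w,w\rangle\le C\epsilon\|w\|_{H^{-3/4}}^2+2\|q_\kappa(D)h\|_{H^{3/4}}\|w\|_{H^{-3/4}}.$$
As $q_\kappa'\gtrsim\langle\xi\rangle^{-3/2}$, for small $\delta$ we obtain, uniformly in $\kappa$,
$$\sup_\tau\|q_\kappa(D)^{1/2}w\|+\|w\|_{L^2H^{-3/4}}\lesssim\|w(0)\|+\|q_\kappa(D)h\|_{L^2H^{3/4}}.\tag{10}$$
Let $Uh$ denote the solution with zero initial data. By (10), $U:L^2H^1\to L^2H^{-1}$ is uniformly bounded.

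**Step 2: $U$ is close to $U_0$.** Let $\|h\|_{L^2H^1}=1$. Choose $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $n\ge1$, put $w_0=U_0h$ and $w_1=\chi(D/n)w_0$. By (7),
$$\|w_0-w_1\|_{L^2H^{-1}}\lesssim n^{-1/2},\qquad\|w_1\|_{L^2H^3}\lesssim n^{7/2}.$$
The function $Uh-w_1$ vanishes at $\tau=0$ and solves
$$(\mathcal D-P)(Uh-w_1)=(1-\chi(D/n))h+n^{-1}\chi'(D/n)w_0+Pw_1.$$
Apply (10) with $\kappa=n^{-1/2}$. The three forcing terms contribute as follows.

- The first contributes $O(n^{-1/4})$.
- The second is supported in $n\le|\xi|\le2n$. There $q_\kappa(\xi)\|\widehat w_0(\cdot,\xi)\|_{L^2_\tau}\lesssim n^{-1/2}$. For $\xi>0$ this follows from the decay in (7), and for $\xi<0$ from $q_\kappa\lesssim n^{-1/2}$. The contribution is $O(n^{-1}n^{3/4}n^{-1/2}n^{1/2})=O(n^{-1/4})$.
- The third contributes $O(\delta n^{7/2})$, because $\|P\|_{H^3\to H^1}\lesssim\delta$.

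Choosing $n=\delta^{-4/15}$ gives
$$\|U-U_0\|_{L^2H^1\to L^2H^{-1}}\lesssim\delta^{1/15}.\tag{11}$$

**Step 3: the nonlocal term.** Let $w$ solve $\mathcal Dw=Pw$ with $w(0)=u(0)$. Then $u=w+UK_Mu$, so
$$u-U_0K_Bu=w+(U-U_0)K_Bu+U(K_M-K_B)u.$$
By (6), (8), (10) and (11),
$$\|u\|_{L^2H^{-1}}\le C\|u(0)\|+C\delta^{1/15}\|u\|_{L^2H^{-1}}.$$
For small $\delta$ the last term is absorbed, and so $\|K_Mu\|_{L^2H^1}\lesssim\|u(0)\|$. Now apply (10) with $\kappa=1$ and $h=K_Mu$. ∎

## 5. Proof of Theorem 1

Let $R_*>0$ be the unique solution of $\epsilon R_*^3=\Omega(R_*)$. For $s>0$ we have $R_*=\epsilon^{-1/(3-s)}$. For $s=0$ we have $R_*\asymp(\epsilon^{-1}\log\epsilon^{-1})^{1/3}$. Hence, for small $\epsilon$,
$$\epsilon R_*^2\le1,\qquad k\epsilon R_*^2\asymp\Gamma_s,\qquad\log(1/\epsilon)\lesssim\Omega(R_*).\tag{12}$$

Write $\operatorname{cut}_R(x)=\max\{-R,\min\{x,R\}\}$. Take $0<R\le R_*$ and set $\mu=a\epsilon R^2$, where $a>0$ is a small constant. Put $\lambda_0=a$. For $A,n\ge1$, define
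$$g_1(\xi)=N\log(A+\langle k,\xi\rangle)+\lambda\langle k,\xi\rangle^s,$$
$$g(\tau,\xi)=\operatorname{cut}_n\big(g_1(\xi+\tau)\big)+\mu\big(\tau+\operatorname{cut}_R\xi\big).$$

By concavity of $\Omega$,
$$\mu\min\{r,2R\}\le2a\frac{\Omega(R_*)}{R_*}\min\{r,R_*\}\le2a\,\Omega(r).$$
Consequently $g(\tau,\cdot)$ has the modulus of continuity
$$\rho(r)=|N|\log(1+r/A)+3a\,\Omega(r),$$
which does not depend on $\tau,k,\epsilon,R,n$. By Lemma 4,
$$\|B^g-B\|_*\le\sum_j\langle j\rangle^2[B]_j\big(e^{\rho(|j|+1)+\rho(1)}-1\big).\tag{13}$$

By (4), this series has a summable majorant for all small $a$ and all $A\ge1$. For $s=0$ and $a\le1/6$, its terms are $O(\langle j\rangle^{-3/2})$. We now use dominated convergence twice. First fix $a\le\min\{\delta,\sigma^2/4\}$ so that the series with $N=0$ is at most $\delta/2$. Then fix $A=A(N)$ so that the series is at most $\delta$.

The function $u=e^{g(\tau,D)}f$ belongs to $\mathcal E$. It solves (9) with $M=B^g$ and
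$$d=(\partial_\tau-\partial_\xi)g=\mu\mathbf 1_{|\xi|>R}\le\min\{\delta,\ \sigma^2\epsilon\xi^2/4\}.$$
Moreover, $\phi=\Delta_B^{-1}f$ satisfies $e^{g(\tau,D)}\phi=\Delta_M^{-1}u$. Apply Proposition 6 and (6), use $|\operatorname{cut}_R|\le R$, and let $n\to\infty$. This gives
$$\|e^{g_1(D+\tau)}f(\tau)\|+\|\langle k,D\rangle^2e^{g_1(D+\tau)}\phi(\tau)\|\le Ce^{-a\epsilon R^2(\tau-2R)}\|e^{g_1(D)}f(0)\|.$$

This holds for every $R\le R_*$ with the same constant. Given $\tau>0$, choose $R=\min\{\tau/4,R_*\}$. Then, by (12),
$$\epsilon R^2(\tau-2R)\ge\tfrac1{32}\min\{\epsilon\tau^3,\ \epsilon R_*^2\tau\}\gtrsim E_s(t).$$
Finally, $e^{g_1}\asymp W$ and $\widehat F(t,\xi)=e^{-\nu k^2t}\widehat f(\tau,\xi-\tau)$. The same relation holds between $\Phi$ and $\phi$. This proves (2). ∎

## 6. Proof of Theorem 2

### 6.1. The family and its complexification

In the variable $v$, the family is $B_\theta=1+\theta\beta$.

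We first check (S) for small real $\theta$. The limits at infinity are Couette flows. Suppose $u\in L^2$ is a Rayleigh eigenfunction. After complex conjugation if necessary, $(z+iv)u=K_{B_\theta}u$ with $\operatorname{Re}z\ge0$. Apply $\mathcal R(z+r)$ and let $r\downarrow0$, to get $u=\mathcal R(z)K_{B_\theta}u$. This operator has norm $O(|\theta|)$ on $H^{-1}$, so $u=0$.

Now cover $J$ by finitely many of the neighborhoods supplied by Proposition 6. The constants in that proposition, and by (13) those in Theorem 1, can then be taken uniform on $J$. Moreover, there is an open rectangle $\mathcal O\subset\mathbb C$ containing $J$ on which the semigroup $S_\theta(\tau)=e^{\tau L_\theta}$ of (3) satisfies
$$\|S_\theta(\tau)\|\le C\qquad(\theta\in\mathcal O,\ \tau\ge0,\ k\ge1,\ 0<\epsilon\le\epsilon_0).\tag{14}$$
The Lions isomorphism depends holomorphically on $\theta$. Hence so do $S_\theta(\tau)$ and
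$$G_\theta=(1-L_\theta)^{-1}=\int_0^\infty e^{-\tau}S_\theta(\tau)\,d\tau.$$

Let $\gamma(\theta)\in[0,\infty]$ be the infimum of $-\operatorname{Re}z$ over the eigenvalues $z$ of $L_\theta$. On $J$ we have $\operatorname{gap}=k\gamma$.

At $\theta=0$,
$$\widehat{S_0(\tau)u}(\xi)=e^{-\epsilon\int_\xi^{\xi+\tau}x^2dx}\,\widehat u(\xi+\tau),\qquad\|S_0(\tau)\|=e^{-\epsilon\tau^3/12}.\tag{15}$$
In particular, $\gamma(0)=\infty$.

**Lemma 7.** *If $p\le0$ is subharmonic on $\mathcal O$, then $\int_J|p|\,d\theta\le C|p(0)|$, with $C=C(J,\mathcal O)$.*

*Proof.* We may assume $p(0)>-\infty$. The Riesz decomposition [12, Ch. 4] gives
$$-p=h+\int\mathsf G(\cdot,\zeta)\,d\varpi(\zeta),$$
where $h\ge0$ is harmonic, $\varpi$ is a positive measure, and $\mathsf G$ is the Green function of $\mathcal O$.

Fix a rectangle $\mathcal O'$ with $J\subset\mathcal O'\Subset\mathcal O$. Harnack's inequality gives $h\le Ch(0)$ on $J$. It also gives $\mathsf G(\cdot,\zeta)\le C\mathsf G(0,\zeta)$ on $J$ when $\zeta\notin\mathcal O'$. When $\zeta\in\mathcal O'$, we have $\int_J\mathsf G(\theta,\zeta)\,d\theta\le C$, since the singularity is logarithmic, and $\mathsf G(0,\zeta)\ge c$. Integrating in $\zeta$ proves the lemma. ∎

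### 6.2. A trace controlled by the gap

**Lemma 8.** *For $\theta\in\mathcal O$, the operator $Q_\theta(\tau)=G_\theta^2S_\theta(\tau)$ is trace class. Its trace $Z(\theta,\tau)$ is holomorphic in $\theta$, and for $\tau>0$,*
$$|Z(\theta,\tau)|\le C\epsilon^{-2}e^{-\gamma(\theta)\tau}.\tag{16}$$

*Proof.* Let $\|h\|=1$ and $u=G_\theta h$. Then $u\in H^1$, because the semigroup maps $L^2$ boundedly into $L^2(j,j+1;H^1)$, uniformly in $j$. Writing $B=B_\theta$, we have
$$ivu-\epsilon(B\partial)^2u=h-u+K_Bu,$$
and the right side is $O(1)$ in $L^2$.

Let $\chi_n=\chi(v/n)$. Pair the equation with $\chi_n^2u$, take real parts, and let $n\to\infty$. The Gårding inequality gives $\epsilon\|u'\|^2\lesssim1$.

Next pair with $v\chi_n^2u$ and take imaginary parts. The functions $v\operatorname{Im}B^2$, $vB'$ and $(v\chi_n^2)'$ are uniformly bounded. Hence
$$\|v\chi_nu\|^2\lesssim\|v\chi_nu\|+\epsilon\|u'\|^2+\epsilon\|u'\|\|u\|.$$
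Thus $\|vu\|\lesssim1$, and the equation gives $\|u''\|\lesssim\epsilon^{-1}$.

The Golden–Thompson inequality gives $\operatorname{tr}e^{-r(v^2+D^4)}\lesssim r^{-3/4}$. Integrating against $e^{-r}$ shows that $(1+v^2+D^4)^{-1/2}$ is Hilbert–Schmidt. Therefore $\|G_\theta\|_{\rm HS}\lesssim\epsilon^{-1}$, and $Q_\theta(\tau)$ has trace norm $O(\epsilon^{-2})$. Being holomorphic in operator norm and bounded in trace norm, it is holomorphic in trace norm.

The root spaces of $Q_\theta(\tau)$ for nonzero eigenvalues are finite-dimensional and invariant under the semigroup. On any finite sum of them, the semigroup is generated by a matrix whose eigenvalues $z_j$ are eigenvalues of $L_\theta$. By Schur's inequality, the trace of $Q_\theta(\tau)$ on this subspace satisfies
$$\Big|\sum_j\frac{e^{\tau z_j}}{(1-z_j)^2}\Big|\le e^{-\gamma\tau}\sum_j|1-z_j|^{-2}\le e^{-\gamma\tau}\|G_\theta\|_{\rm HS}^2.$$
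By Lidskii's theorem [13, Ch. 3], the trace is the sum of the eigenvalues. This gives (16). ∎

In particular, $Z(0,\tau)=0$. Also, $G_\theta$ is compact and norm continuous, so its nonzero eigenvalues persist under small changes of $\theta$. Hence $\gamma$ is upper semicontinuous, and therefore measurable.

### 6.3. The first variation of the trace

**Lemma 9.** *For $\tau\ge1$,*
$$Y(\tau):=\partial_\theta Z(0,\tau)=\int_0^\infty re^{-r}I(\tau+r)\,dr,$$
*where*
$$I(\tau)=\frac{\widehat\beta(\tau)}{2\pi}e^{-\epsilon\tau^3/12}\int_{\mathbb R}e^{-\epsilon\tau x^2}\Big[\frac{\tau^2}{k^2+(x-\tau/2)^2}-1\Big]dx.\tag{17}$$

*Proof.* The derivative of $L_\theta$ at $\theta=0$ is
$$V=\epsilon(2\beta\partial^2+\beta'\partial)+i\beta'(\partial^2-k^2)^{-1}.$$
Its Fourier kernel is
$$V(\xi,\eta)=\frac{\widehat\beta(\xi-\eta)}{2\pi}\Big[\frac{\xi-\eta}{k^2+\eta^2}-\epsilon\eta(\xi+\eta)\Big].$$
By Duhamel's formula and (15), the operator $\partial_\theta S_\theta(\tau)|_{\theta=0}$ has the continuous Fourier kernel
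$$\int_0^\tau e^{-\epsilon\int_\xi^{\xi+\tau-r}x^2dx}\;V(\xi+\tau-r,\eta-r)\;e^{-\epsilon\int_{\eta-r}^\eta x^2dx}\,dr.$$
Set $\eta=\xi$, integrate in $\xi$, and substitute $p=\xi-r$. The result is
$$\tau\int V(p+\tau,p)\,e^{-\epsilon\tau^3/12-\epsilon\tau(p+\tau/2)^2}dp.$$
With $x=p+\tau/2$, we have $\epsilon\tau p(2p+\tau)=2\epsilon\tau x^2-\epsilon\tau^2x$. This has mean $1$ with respect to the normalized Gaussian $e^{-\epsilon\tau x^2}$. So the diagonal integral equals $I(\tau)$.

Now $Q_\theta(\tau)=\int_0^\infty re^{-r}S_\theta(\tau+r)\,dr$. For fixed $\epsilon$, the kernel above (locally uniformly) and the $L^1$ norm of its diagonal grow at most polynomially in $\tau$. Thus $\partial_\theta Q_\theta(\tau)|_{\theta=0}$ is a trace class operator with a continuous kernel and an integrable diagonal. Its trace is the integral of the diagonal: apply [13, Ch. 3] on $[-n,n]$ and let $n\to\infty$. Fubini's theorem finishes the proof. ∎

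### 6.4. An upper bound for the gap

**Proposition 10.** *Suppose that $\epsilon$ is small, that $\epsilon\tau^3\ge300$, and that $k/\tau\notin(1/2,2)$. Then*
$$\int_J\gamma(\theta)\,d\theta\le\frac C\tau\Big(\log\frac1\epsilon+\epsilon\tau^3+\log_+\frac1{|\widehat\beta(\tau)|}\Big).\tag{18}$$

*Proof.* We may assume $\widehat\beta(\tau)\ne0$. We first bound the Gaussian mean of the bracket in (17) away from zero.

If $k\ge2\tau$, the bracket is at most $-3/4$ everywhere. If $k\le\tau/2$, it is at least $-1$ everywhere, and at least $1/2$ for $|x|\le\tau/10$. By Chebyshev's inequality, the set $|x|>\tau/10$ has normalized Gaussian mass at most $50/(\epsilon\tau^3)\le1/6$. So in this case the mean is at least $1/4$. In both cases,
$$|I(\tau)|\gtrsim|\widehat\beta(\tau)|\,(\epsilon\tau)^{-1/2}e^{-\epsilon\tau^3/12}.\tag{19}$$

The assumptions on $\beta$ give $|\widehat\beta(\xi)|+|\partial_\xi\widehat\beta(\xi)|\lesssim\langle\xi\rangle^{-4}$. The bracket in (17) and its $\tau$-derivative are $O(\tau^2)$. Hence $|I|+|I'|\lesssim\epsilon^{-1/2}$ on $[1,\infty)$.

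By Lemma 9, $Y$ and $Y'$ obey the same bound. Since $(1-\partial_\tau)^2Y=I$, so do $Y''$ and $Y'''$. On the half-line $[\tau,\infty)$ we use the Landau–Kolmogorov inequality
$$\|Y^{(j)}\|_\infty\lesssim\|Y\|_\infty^{1-j/3}\|Y'''\|_\infty^{j/3},\qquad j=1,2.$$
It yields $|I(\tau)|\lesssim\epsilon^{-1/3}\sup_{[\tau,\infty)}|Y|^{1/3}$. Thus there is $\tau'\ge\tau$ with
$$|Y(\tau')|\ge c\,\epsilon|I(\tau)|^3.\tag{20}$$

The function $Z(\theta,\tau')/\theta$ is holomorphic on $\mathcal O$ and equals $Y(\tau')$ at $0$. By (16) and the maximum principle, it is bounded by $C_2\epsilon^{-2}$. So
$$p(\theta)=\log\Big|\frac{\epsilon^2Z(\theta,\tau')}{C_2\,\theta}\Big|$$
is subharmonic and nonpositive. By (16),
$$\tau\gamma(\theta)\le\tau'\gamma(\theta)\le C+|p(\theta)|-\log|\theta|.$$
Integrate over $J$ and apply Lemma 7. Bounding $|p(0)|$ by (19) and (20) gives (18). ∎

### 6.5. Conclusion of the proof

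**Part (a).** The lower bound on the gap follows by applying Theorem 1 to an eigenfunction.

For the upper bound, at least one $\tau\in\{R_*,4R_*\}$ has $k/\tau\notin(1/2,2)$. For small $\epsilon$, this $\tau$ is large and $\epsilon\tau^3\ge\Omega(R_*)\ge300$. By (12), (18) and the hypothesis on $\widehat\beta$,
$$\int_J\operatorname{gap}\,d\theta=k\int_J\gamma\,d\theta\lesssim k\frac{\Omega(R_*)}{R_*}\asymp\Gamma_s.$$
Fatou's lemma gives the assertion about the $\liminf$.

Since $\|S_\theta(\tau)\|\ge e^{-\gamma(\theta)\tau}$, we also get
$$\int_J\log\|S_\theta(kt)\|\,d\theta\ge-C\Gamma_st.$$
On the other hand, $\log\|S_\theta(\tau)\|-\log C$ is subharmonic in $\theta$, and it is nonpositive by (14). Lemma 7 and (15) give
$$\int_J\log\|S_\theta(kt)\|\,d\theta\ge-C(1+\nu k^2t^3).$$
The norms of $L^2(dy)$ and $L^2(dv)$ are uniformly equivalent. So these two bounds prove the third inequality in (a).

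It remains to give examples. For $s=1$, take $\beta=\operatorname{sech}v$. For $s<1$, choose an even, nonnegative, nonzero, compactly supported $\varphi\in\mathcal G_s$, and put
$$\beta=(\varphi*\varphi)\,h,\qquad\widehat h(\xi)=\begin{cases}e^{-|\xi|^s},&0<s<1,\\ \langle\xi\rangle^{-m-2},&s=0.\end{cases}$$
Then $\beta\in\mathcal G_s$ has compact support, and
$$\widehat\beta(\xi)=(2\pi)^{-1}(\widehat\varphi^{\,2}*\widehat h)(\xi)\gtrsim\widehat h(|\xi|+1).$$

**Part (b).** For $\theta\ne0$, we have $b_\theta'\in\mathcal G_s$ if and only if $\beta\in\mathcal G_s$. If $\beta\in\mathcal G_s$, Theorem 1 applies.

Suppose $\beta\notin\mathcal G_s$. Since $\beta$ is real, there is no $a>0$ for which $\widehat\beta(\xi)=O(e^{-a\xi^s})$ as $\xi\to+\infty$. So we can choose $\tau_n\to\infty$ with
$$|\widehat\beta(\tau_n)|\ge e^{-\tau_n^s/n},\qquad\tau_n\ge2k,\qquad\tau_n^s/n\ge300+\log\tau_n.$$
Put $\epsilon_n=\tau_n^{s-3}/n$. Then $\epsilon_n\tau_n^3=\tau_n^s/n$ and $\log(1/\epsilon_n)\le3\log\tau_n$. At viscosity $\nu_n=k\epsilon_n$, estimate (18) gives
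$$\int_J\operatorname{gap}\,d\theta\le Ck\,\tau_n^{s-1}/n=Cn^{-2/(3-s)}\,\Gamma_s.$$
By Fatou's lemma, $\liminf_{\nu\to0}\operatorname{gap}(\theta)/\Gamma_s=0$ for almost every $\theta\in J$. ∎

## 7. Proof of Theorem 3

The heat flow preserves (M) and the bounds in (R$_s$). Define $B(\alpha,v)$ by $B(\alpha,b(\alpha,y))=\partial_yb(\alpha,y)$. Then (4)–(6) hold uniformly in $\alpha$. The chain rule gives
$$\partial_\alpha B=B^2B'',\qquad\mathcal Df=\epsilon B(\epsilon\tau)^2\partial^2f+K(\tau)f,\qquad K(\tau)=K_{B(\epsilon\tau)}.$$

Steps 1 and 2 of Proposition 6 use the coefficients only pointwise in time. They therefore apply when $\|M(\tau)-B(\epsilon\tau)\|_*\le\delta$. They also apply with $M^2\partial^2=\partial M^2\partial-(M^2)'\partial$ in place of the diffusion term $(M\partial)^2$. Step 3 and Section 5 then apply unchanged, once we prove
$$\|u\|_{L^2H^{-1}}\le C\|u-U_0Ku\|_{L^2H^{-1}}\tag{21}$$
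for small $\epsilon$.

The equation for $B$ shows that $\alpha\mapsto B(\alpha)$ is Lipschitz into $W^{2,\infty}$. Hence $\alpha\mapsto K_{B(\alpha)}$ is Lipschitz in the operator norm from $H^{-1}$ to $H^1$, uniformly in $k$. It tends to zero as $\alpha\to\infty$, because $\|\partial_y^2b(\alpha)\|_{W^{1,\infty}}\to0$. By Neumann series and compactness, Lemma 5 therefore holds for all the frozen coefficients $B(\alpha)$ with a single constant.

Choose a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$. For $a\in\mathbb R$, set $\varphi_a(\tau)=\ell^{-1/2}\varphi((\tau-a)/\ell)$. With $a_+=\max\{a,0\}$,
$$(1-U_0K(a_+))\varphi_au=\varphi_a(u-U_0Ku)+[\varphi_a,U_0]Ku+U_0(K-K(a_+))\varphi_au.\tag{22}$$

We have $\|\varphi_a(\tau)-\varphi_a(\tau-r)\|_{L^2_a}\lesssim\min\{1,r/\ell\}$. Minkowski's inequality, used as in (7), gives
$$\big\|[\varphi_a,U_0]h\big\|_{L^2_aL^2H^{-1}}\lesssim\varrho(\ell)\|h\|_{L^2H^1},\qquad\varrho(\ell)^2=\iint\frac{\min\{1,|\xi-\eta|/\ell\}^2}{\langle\xi\rangle^2\langle\eta\rangle^2}\,d\xi\,d\eta.$$
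By dominated convergence, $\varrho(\ell)\to0$ as $\ell\to\infty$.

Apply the frozen estimate (8) to (22), and take the $L^2$ norm in $a$. This gives
$$\|u\|_{L^2H^{-1}}\le C\|u-U_0Ku\|_{L^2H^{-1}}+C(\varrho(\ell)+\epsilon\ell)\|u\|_{L^2H^{-1}}.$$
Choosing $\ell$ large and then $\epsilon$ small proves (21). ∎
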